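\documentclass[12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Rr}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Hess}{\operatorname{Hess}}
\newcommand{\II}{\mathrm{II}}
\newcommand{\hg}{\widehat g}
\newcommand{\hG}{\widehat G}

\title[Positive Ricci curvature on products with the two-sphere]
{Positive Ricci curvature on products of hypersurfaces with the two-sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{53C20, 53C21, 57R65}
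\keywords{Positive Ricci curvature, surgery, open book, circle action, gluing}

\begin{document}
\begin{abstract}
Let \(M\) be a closed simply connected embedded hypersurface of
Euclidean space, of dimension at least five. We prove that
\(M\times S^2\) admits a metric of positive Ricci curvature. More
generally, if a ball is obtained from a compact manifold \(W\) by
attaching handles of index at least three, then the open book with
page \(W\) and trivial monodromy admits a circle-invariant metric of
positive Ricci curvature. The proof removes the cocores of the handles
one at a time and imposes no condition on their geometry.
\end{abstract}
\maketitle

\section{Introduction}

A basic problem in Riemannian geometry is to decide how much more
restrictive positive Ricci curvature is than positive scalar
curvature. By Myers' theorem, a closed manifold of positive Ricci
curvature has finite fundamental group. It is a long-standing question
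whether every closed simply connected manifold of positive scalar
curvature also admits positive Ricci curvature.

Products with the two-sphere are a natural test. For any closed
manifold \(M\), shrinking the second factor gives \(M\times S^2\)
positive scalar curvature, but leaves the Ricci curvature in the
directions of \(M\) unchanged. This leads to the following special case:
\begin{quote}
\emph{For which closed simply connected manifolds \(M\) does
\(M\times S^2\) admit a metric of positive Ricci curvature?}
\end{quote}
We show that it does for every hypersurface of Euclidean space of
dimension at least five. We do not settle the question for arbitrary
\(M\).

Positive scalar curvature is preserved by surgeries of codimension at
least three, by Gromov and Lawson~\cite{GL} and Schoen and
Yau~\cite{SY}. Their construction requires nothing of the geometry of
the surgery sphere, so it can be repeated along a whole handle
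decomposition; see Carr~\cite{Carr} and Gajer~\cite{Gajer}.
For Ricci curvature, Sha and Yang~\cite{ShaYang} proved a surgery
theorem and applied it to connected sums of products of spheres.
Wraith~\cite{Wraith} and Reiser~\cite{Reiser} extended it. These
theorems assume a prescribed product metric near the surgery locus,
which is the main obstacle to iterating them.

The earlier constructions closest to ours use a small circle or sphere
factor. Anderson~\cite{Anderson} performed surgery on short circles by
inserting the Riemannian Schwarzschild metric. Reiser~\cite{Reiser2}
obtained positive Ricci curvature after surgery on a fibre of a circle
bundle over a Ricci-positive base. Hupp, Naber and Wang~\cite{HNW}
used a warped sphere factor to change the topology of the base locally
under a lower Ricci bound; see also Zhou~\cite{Zhou}. Reiser and
Tripaldi~\cite{RT} studied surgery for Bakry--\'Emery Ricci curvature,
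whose positivity on \(M\) gives positive Ricci curvature on
\(M\times S^k\) for sufficiently large \(k\). Here the auxiliary factor
is a single circle, and the surgery takes place along a submanifold
with arbitrary induced metric and second fundamental form.

\subsection{Main results}

\begin{theorem}\label{thm:main}
Let \(M\subset\Rr^{d+1}\), \(d\ge5\), be a closed, simply connected,
smoothly embedded hypersurface. Then \(M\times S^k\) admits a metric of
positive Ricci curvature for every \(k\ge2\).
\end{theorem}

For a compact manifold \(W\) with nonempty boundary, put
\[
 X_W=\partial(W\times D^2)=(W\times S^1)\cup(\partial W\times D^2).
\]
This is the open book with page \(W\) and trivial monodromy. Rotation
of \(D^2\) defines a circle action on \(X_W\) with orbit space \(W\)
and fixed set \(\partial W\). If \(W=M\times[0,1]\), then
\(X_W\cong M\times S^2\).

\begin{theorem}[Open books]\label{thm:book}
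Suppose that the ball \(D^n\) is obtained from a compact manifold
\(W^n\) by attaching handles of index at least three. Then \(X_W\)
admits a circle-invariant metric of positive Ricci curvature.
The hypothesis holds for every compact smooth domain
\(W\subset\Rr^n\), \(n\ge6\), such that \(W\) and all components of
\(\partial W\) are simply connected.
\end{theorem}

\begin{remark}
Both numerical bounds are sharp, by Myers' theorem. The case \(k=1\)
of Theorem~\ref{thm:main} is false. The ball is obtained from
\(W=S^1\times D^{n-1}\) by attaching one handle of index two, and in
that case \(X_W\cong S^1\times S^n\).
\end{remark}

Grove and Searle~\cite{GS} proved that an isometric circle action on a
sphere of positive sectional curvature is equivalent to a linear one
if its fixed set has codimension two. Under positive Ricci curvature,
the fixed set can instead have any fundamental group that a homology
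sphere can have.

\begin{corollary}\label{cor:spheres}
Let \(\pi\) be a finitely presented group with
\(H_1(\pi;\mathbb Z)=H_2(\pi;\mathbb Z)=0\). For every \(n\ge7\), the
standard sphere \(S^{n+1}\) has a metric of positive Ricci curvature
and an isometric circle action whose fixed set is a homology
\((n-1)\)-sphere with fundamental group \(\pi\).
\end{corollary}

\subsection{The construction}
Let \(g\) be a metric and \(r\) a smooth positive function on a compact
manifold \(B\) with boundary. On \(B\times S^1\), consider
\[
 G=g+r^2d\theta^2 .
\]
Its Ricci tensor is \(\Ric_g-r^{-1}\Hess_gr\) on \(TB\), takes the
value \(-r^{-1}\Delta_gr\) on a unit vector tangent to the circle, and
has no mixed terms. We call \((g,r)\) \emph{admissible} if
\begin{equation}\label{eq:admissible}
 \Ric_G>0\quad\text{on }B\times S^1,
 \qquad \II_g>0\quad\text{on }\partial B .
\end{equation}
No condition is imposed on the normal derivative of \(r\). The boundary
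of \(B\times S^1\) may therefore be very concave in the circle
direction. Admissibility is unchanged when \(r\) is multiplied by a
positive constant.

Section~\ref{sec:models} describes the handle decompositions and the
Schwarzschild model. Section~\ref{sec:drill} proves that an admissible
pair still exists after one removes a tubular neighborhood of a framed
submanifold \(A\) of codimension at least three. We insert a small
Schwarzschild metric in the directions normal to \(A\). If \(t\) is the
distance to its horizon, the geometry of \(A\) produces an error of
order \(t^{-1}\) in the Ricci tensor. A conformal change with exponent
\(-\eps t^\gamma\), where \(\gamma<1\) is close to one, contributes a
positive term of order \(\eps t^{\gamma-2}\) in every direction. This
term dominates the error, and the same change makes a level set of
\(t\) strictly convex.

Section~\ref{sec:gluing} attaches \(\partial B\times D^2\) to
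\(B\times S^1\). After the circle has been made short, the disk
supplies all the convexity needed in the circle direction. The strict
convexity of \(\partial B\) leaves room for a warping which makes the
Ricci curvature of the cap positive.

\subsection{Conventions and notation}
We write \(\Delta=\operatorname{tr}\Hess\) and
\(\II(Y,Z)=\langle\nabla_Y\nu,Z\rangle\), where \(\nu\) is the outward
unit normal. Thus a Euclidean ball has \(\II>0\). Inequalities between
symmetric tensors are inequalities of quadratic forms, and \(h_{S^q}\)
is the unit round metric. Corners arising from products and handle
attachments are rounded. For a metric \(G\) in dimension \(n+1\) and
any metric \(g\) on a manifold with boundary, we have
\begin{align}
 \Ric_{e^{2u}G}&=\Ric_G-(n-1)\Hess_Gu-(\Delta_Gu)G
                  +(n-1)\bigl(du^2-|du|^2G\bigr),\label{eq:confric}\\
 \II_{e^{2u}g}&=e^u\bigl(\II_g+\nu(u)\,g\bigr).\label{eq:confII}
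\end{align}

\section{Handles and the Schwarzschild model}\label{sec:models}

We first verify the last assertion of Theorem~\ref{thm:book}. We then
record the properties of the model metric used in
Section~\ref{sec:drill}.

\subsection{Simply connected domains}

\begin{lemma}\label{lem:handles}
Let \(W\subset\Rr^n\), \(n\ge6\), be a compact smooth domain such that
\(W\) and all components of \(\partial W\) are simply connected. Then
\(D^n\) is obtained from \(W\) by attaching handles of index at least
three.
\end{lemma}
\begin{proof}
Place \(W\) in the interior of a large ball \(D^n\), and let \(Z\) be a
component of the closure of \(D^n\setminus W\). Each component of
\(\partial W\) separates \(D^n\), and \(W\) is connected. Hence
\(\partial_-Z=Z\cap W\) is a single component of \(\partial W\). By van
Kampen's theorem, \(\pi_1(Z)\) is a free factor of \(\pi_1(D^n)\), so
it is trivial. By excision, \(H_i(Z,\partial_-Z)\) is a summand of
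\[
 H_i(D^n,W)\cong\widetilde H_{i-1}(W),
\]
which vanishes for \(i\le2\). Thus \((Z,\partial_-Z)\) is
\(2\)-connected. An \(n\)-dimensional cobordism which is
\(j\)-connected relative to one end, with \(j\le n-4\), has a handle
decomposition on that end without handles of index at most
\(j\)~\cite{Wall}. Apply this with \(j=2\) to each \(Z\).
\end{proof}

\subsection{The model metric}
Fix \(q\ge2\) and \(\delta\ge0\). For \(x\in\Rr^{q+1}\) with
\(s=|x|>\delta\), put
\begin{equation}\label{eq:model}
 \mu=\Bigl(\frac\delta s\Bigr)^{q-1},\qquad
 h_\delta=(1+\mu)^{4/(q-1)}|dx|^2,\qquad
 w=\frac{1-\mu}{1+\mu}.
\end{equation}
For \(\delta>0\), the metric \(h_\delta+w^2d\theta^2\) is the
Riemannian Schwarzschild metric in isotropic coordinates. Define
\[
 t=\int_\delta^s\bigl(1+\mu(\sigma)\bigr)^{2/(q-1)}d\sigma,
 \qquad F=s(1+\mu)^{2/(q-1)},
\]
so that \(h_\delta=dt^2+F^2h_{S^q}\). If \(\delta=0\), then \(w=1\) and
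\(t=F=s\). Since \(0\le\mu<1\), we always have
\begin{equation}\label{eq:st}
 s-\delta\le t\le4s,\qquad F\ge s .
\end{equation}
Primes denote derivatives with respect to \(t\).

\begin{lemma}\label{lem:model}
With respect to \(h_\delta\), we have \(w'\ge0\) and
\begin{gather}
 \Ric=w^{-1}\Hess w,\qquad \Delta w=0,\qquad
 |w^{-1}\Hess w|\le C(q)s^{-2},\label{eq:static}\\
 0\le\Hess t\le\frac{qt}{s^2}\,h_\delta,\qquad
 \frac1{2qt}\le\Delta t+\frac{w'}w\le\frac{2q}t .\label{eq:hesst}
\end{gather}
\end{lemma}
\begin{proof}
Differentiating \eqref{eq:model} gives
\[
 F'=w,\qquad w'=\frac{(q-1)(1-w^2)}{2F},\qquad w''=-\frac{qww'}F .
\]
The radial and spherical eigenvalues of the Ricci tensor are therefore
\[
 -\frac{qF''}F=-\frac{qw'}F,\qquad
 -\frac{F''}F+(q-1)\frac{1-F'^2}{F^2}=\frac{w'}F .
\]
These equal the corresponding eigenvalues \(w''/w\) and \(w'F'/(wF)\)
of \(w^{-1}\Hess w\). This proves \eqref{eq:static}.

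The Hessian of \(t\) vanishes radially and has eigenvalue \(w/F\) on
the spheres. The function \(wF\) tends to zero with \(t\), and
\[
 (wF)'=w^2+\tfrac{q-1}2(1-w^2)\in[\tfrac12,q].
\]
Hence \(t/2\le wF\le qt\), and \(w/F\le qt/s^2\). Finally,
\[
 \Delta t+\frac{w'}w=\frac{qw^2+\frac{q-1}2(1-w^2)}{wF},
\]
and the numerator also lies in \([\frac12,q]\).
\end{proof}

\section{Removing a submanifold}\label{sec:drill}

A compact submanifold \(A\subset B\) is \emph{neat} if it is transverse
to \(\partial B\) and \(\partial A=A\cap\partial B\). We allow
\(\partial A\) to be empty and \(A\) to be a point.

\begin{theorem}[Removal of a submanifold]\label{thm:drill}
Let \(B^n\) carry an admissible pair \((g,r)\), and let \(A\subset B\)
be a neat submanifold of codimension \(q+1\ge3\) with trivial normal
bundle. Then the complement of an open tubular neighborhood of \(A\),
with its corner rounded, carries an admissible pair.
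\end{theorem}

We insert the model, estimate the resulting curvature, and then correct
it by a conformal change. The parameters are chosen at the end of the
section.

\subsection{Inserting the model}
After an isotopy, \(A\) is a product in a geodesic collar of
\(\partial B\). Choose an orthonormal normal framing and a tubular
neighborhood
\[
 A\times\{x\in\Rr^{q+1}:|x|\le\rho\}\subset B,\qquad \rho\le1,
\]
whose derivative along \(A\) is this framing and which meets
\(\partial B\) exactly in the fibres over \(\partial A\). For example,
apply to the framing the exponential map of an auxiliary metric which
is a product in the same collar. If \(g_A\) is the induced metric on
\(A\), then
\[
 e=g-(g_A+|dx|^2)
\]
is a smooth tensor which vanishes at \(x=0\).

For \(0\le\delta<\rho\), define on \(\{\delta<s\le\rho\}\)
\begin{equation}\label{eq:hat}
 g_\delta=g_A+h_\delta,\qquad
 \hg=g_\delta+e=g+h_\delta-|dx|^2,\qquad
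 \hG=\hg+(rw)^2d\theta^2 .
\end{equation}
When \(\delta=0\), we have \(\hG=G\). The metrics \(g\), \(g_\delta\)
and \(\hg\) are uniformly equivalent. Throughout this section, the
positive constants \(c,C\), and those implicit in \(O(\cdot)\), are
independent of \(\delta\) and of the parameter \(\eps\) introduced
below. The symbol \(\partial\) denotes differentiation in a fixed
finite product atlas.

\begin{lemma}\label{lem:errors}
On \(\{\delta<s\le\rho\}\), we have
\begin{gather}
 \Ric_{\hG}\ge-Ct^{-1}\hG,\label{eq:E1}\\
 |dt|_{\hG}^2=1+O(s),\qquad \Hess_{\hG}t\ge-C\hG,\qquad
 \Delta_{\hG}t\ge\Bigl(\frac1{2q}-Cs\Bigr)\frac1t .\label{eq:E2}
\end{gather}
Every smooth function \(f\) independent of \(\theta\) satisfies
\begin{equation}\label{eq:E3}
 |\Hess_{\hG}f|_{\hG}\le C\bigl(|\partial^2f|+t^{-1}|\partial f|\bigr).
\end{equation}
\end{lemma}
\begin{proof}
The Christoffel symbols of \(g_\delta\) are \(O(s^{-1})\), and their
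first derivatives are \(O(s^{-2})\). Since \(e\) is smooth and
\(e=O(s)\), the connection \(\nabla\) of \(g_\delta\) satisfies
\(\nabla e=O(1)\) and \(\nabla^2e=O(s^{-1})\). The difference
\(D=\nabla^{\hg}-\nabla\) is linear in \(\nabla e\), with coefficients
given by \(\hg^{-1}\). Thus
\begin{equation}\label{eq:D}
 \hg^{-1}-g_\delta^{-1}=O(s),\qquad D=O(1),\qquad \nabla D=O(s^{-1}).
\end{equation}
The two Ricci tensors differ by contractions of \(\nabla D\) and
\(D\otimes D\), so
\[
 \Ric_{\hg}=\Ric_{g_A}+\Ric_{h_\delta}+O(s^{-1}).
\]
By \eqref{eq:hesst}, \(|dw|/w=O(t^{-1})\). By \eqref{eq:st},
\(s^{-1}\le4t^{-1}\). It follows that
\begin{align*}
 \frac{\Hess_{\hg}(rw)}{rw}
 &=\frac{\Hess_{\hg}w}w
   +\frac{dr\otimes dw+dw\otimes dr}{rw}+\frac{\Hess_{\hg}r}r\\
 &=\frac{\Hess_{h_\delta}w}w+O(t^{-1}).
\end{align*}
By \eqref{eq:static}, the leading term equals \(\Ric_{h_\delta}\).
It is \(O(s^{-2})\) and has zero trace for \(g_\delta\), so its trace
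for \(\hg\) is \(O(s^{-1})\). Both blocks of \(\Ric_{\hG}\) are
therefore \(O(t^{-1})\), which proves \eqref{eq:E1}.

The Hessian of \(f\) for \(\hG\) has no mixed terms. It equals
\(\Hess_{\hg}f\) on \(TB\), and its value on a unit circle vector is
\(\langle df,d\log(rw)\rangle_{\hg}\). This gives \eqref{eq:E3}.
For \(f=t\), \eqref{eq:D} shows that the two blocks are
\[
 \Hess_{h_\delta}t+O(1),\qquad (1+O(s))\frac{w'}w+O(1).
\]
Now \eqref{eq:E2} follows from \eqref{eq:hesst} and \(t\le4s\). For the
lower bound on the circle block, note that the coefficient of
\(w'/w\) is \(|dt|^2_{\hg}\ge0\).
\end{proof}

\subsection{The conformal factor}
We retain only the region \(t\ge\delta^2\). There
\begin{equation}\label{eq:ts}
 t\ge s^2/4 .
\end{equation}
Indeed, this is immediate if \(s\le2\delta\), and otherwise
\(t\ge s-\delta\ge s/2\). The region has an \emph{old face}, contained
in \(\partial B\), and for \(\delta>0\) a \emph{new face}
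\(\{t=\delta^2\}\).

Choose a smooth function \(\tau\le0\) on \(A\) which vanishes exactly
on \(\partial A\) and has nonzero derivative there. Regard it as a
function on the tube. Fix \(\beta\in C_c^\infty(\Rr)\) with
\(\beta(0)=0\) and \(\beta'(0)=1\). For a constant \(\eta\in(0,1]\), put
\begin{equation}\label{eq:phi}
 \gamma=1-\frac1{4qn},\qquad
 \psi=s^\gamma\beta(\tau/s),\qquad
 \varphi=-t^\gamma+\eta\psi .
\end{equation}
The first term of \(\varphi\) improves the Ricci curvature and the new
face. The second improves the old face.

\begin{lemma}\label{lem:gain}
There are \(\eta,c>0\) and \(s_0\in(0,\rho/2)\) with the following
properties. For all \(\delta\ge0\) and \(0<\eps\le1\), on
\(\{\delta<s\le s_0,\ t\ge\delta^2\}\) we have
\begin{equation}\label{eq:gain}
 \Ric_{e^{2\eps\varphi}\hG}\ge\Ric_{\hG}+c\eps t^{\gamma-2}\hG .
\end{equation}
The outward \(\hg\)-unit normals of the two faces satisfy
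\begin{equation}\label{eq:normal}
 \nu(\varphi)\ge cs^{\gamma-1}\ \text{ on the old face},\qquad
 \nu(\varphi)\ge ct^{\gamma-1}\ \text{ on the new face}.
\end{equation}
On both faces, \(\II_{\hg}\ge-C\hg\).
\end{lemma}
\begin{proof}
Until \(\eta\) and \(s_0\) are fixed, all constants are independent of
them. Write
\[
 Lf=-(n-1)\Hess_{\hG}f-(\Delta_{\hG}f)\hG .
\]
By \eqref{eq:E2} and the choice of \(\gamma\),
\begin{align*}
 L(-t^\gamma)
 &=\gamma t^{\gamma-1}\bigl((n-1)\Hess_{\hG}t+(\Delta_{\hG}t)\hG\bigr)\\
 &\qquad-\gamma(1-\gamma)t^{\gamma-2}\bigl((n-1)dt^2+|dt|^2\hG\bigr)\\
 &\ge\gamma t^{\gamma-2}\Bigl(\frac1{2q}-n(1-\gamma)-Cs\Bigr)\hG
 =\gamma t^{\gamma-2}\Bigl(\frac1{4q}-Cs\Bigr)\hG .
\end{align*}
Since \(\beta\) has compact support,
\(|\partial^j\psi|\le Cs^{\gamma-j}\) for \(j=1,2\). Hence
\eqref{eq:E3} and \(t\le4s\) give
\[
 |L\psi|\le Ct^{\gamma-2},\qquad
 |d\varphi|^2\le Ct^{2\gamma-2}\le Cs^\gamma t^{\gamma-2}.
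\]
Substitution in \eqref{eq:confric} yields
\begin{equation}\label{eq:gain2}
 \Ric_{e^{2\eps\varphi}\hG}-\Ric_{\hG}
 \ge\eps t^{\gamma-2}\Bigl(\frac\gamma{4q}-C\eta-Cs^\gamma\Bigr)\hG .
\end{equation}

On the old face, \(\nu=\nabla^{\hg}\tau/|d\tau|\). The covectors
\(d\tau\) and \(dt\) are orthogonal for the product metric
\(g_\delta\), so \(\nu(t)=O(s)\) by \eqref{eq:D}. Since \(\tau=0\) on
this face, \(\nu(\psi)=s^{\gamma-1}|d\tau|\). By \eqref{eq:ts} and
\(\gamma>1/2\), the product \(t^{\gamma-1}s\) is bounded. Therefore
\begin{equation}\label{eq:old}
 \nu(\varphi)\ge c\eta s^{\gamma-1}-C .
\end{equation}
Also \(\Hess_{\hg}\tau=\Hess_{g_A}\tau+O(1)\) is bounded, so this face
has bounded second fundamental form.

On the new face, \(\nu=-\nabla^{\hg}t/|dt|\), and
\begin{equation}\label{eq:new}
 \nu(\varphi)\ge(c-C\eta)t^{\gamma-1}.
\end{equation}
Here \(t=\delta^2\le s^2\). By \eqref{eq:hesst} and \eqref{eq:D},
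\(\Hess_{\hg}t\) is bounded on this face, and so is its second
fundamental form.

Choose \(\eta\) small in \eqref{eq:gain2} and \eqref{eq:new}, and then
\(s_0\) small in \eqref{eq:gain2} and \eqref{eq:old}.
\end{proof}

\subsection{Choice of the parameters}

\begin{proof}[Proof of Theorem~\ref{thm:drill}]
Fix \(\eta,s_0\) as in Lemma~\ref{lem:gain}. Choose a smooth function
\(\chi(s)\in[0,1]\) which is one for \(s\le s_0\) and zero for
\(s\ge2s_0\). In the formulas \eqref{eq:model} for \(h_\delta\) and
\(w\), replace \(\mu\) by \(\chi\mu\). This changes nothing for
\(s\le s_0\), and it allows \(\hg\) and \(rw\) to be extended by \(g\)
and \(r\) outside the tube. Put
\[
 u=\eps\chi\varphi,\qquad
 (g_{\eps,\delta},r_{\eps,\delta})=(e^{2u}\hg,\ e^urw).
\]
We choose \(\eps\), an auxiliary radius \(s_1\), and \(\delta\), in
this order.

First take \(\delta=0\), so that \(\hG=G\). On \(\{0<s\le s_0\}\),
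\eqref{eq:gain}, \eqref{eq:normal} and \eqref{eq:confII} show that the
conformal change preserves both inequalities \eqref{eq:admissible}.
On the compact set \(B\setminus\{s<s_0\}\), it tends smoothly to the
identity as \(\eps\to0\). We can therefore fix \(\eps>0\) so that
\((g_{\eps,0},r_{\eps,0})\) satisfies \eqref{eq:admissible} at every
point of \(B\setminus A\).

Next let \(\delta\ge0\) be arbitrary. On
\(\{s\le s_0,\ t\ge\delta^2\}\), \eqref{eq:E1} and \eqref{eq:gain} give
\[
 \Ric_{e^{2u}\hG}\ge t^{-1}\bigl(c\eps t^{\gamma-1}-C\bigr)\hG .
\]
By \eqref{eq:confII} and Lemma~\ref{lem:gain}, the second fundamental
forms of the old and new faces are bounded below by
\[
 e^u\bigl(c\eps s^{\gamma-1}-C\bigr)\hg
 \quad\text{and}\quad
 e^u\bigl(c\eps t^{\gamma-1}-C\bigr)\hg ,
\]
respectively. Since \(\gamma<1\) and \(t\le4s\), there is
\(s_1\in(0,s_0)\), independent of \(\delta\), such that all three lower
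bounds are positive for \(s\le s_1\).

Finally, on the compact set \(B\setminus\{s<s_1\}\), the pair
\((g_{\eps,\delta},r_{\eps,\delta})\) converges smoothly to
\((g_{\eps,0},r_{\eps,0})\) as \(\delta\to0\). Fix \(\delta>0\) so
small that \eqref{eq:admissible} holds there and
\(\delta+\delta^2<s_1\). The new face then lies in \(\{s<s_1\}\).

Remove the open tube bounded by the new face. On the remaining manifold
the Ricci inequality holds everywhere, and both boundary faces are
strictly convex. They meet transversally, since \(d\tau\) and \(dt\)
are independent. Lemma~\ref{lem:corner} rounds the corner inside this
manifold, keeping the boundary strictly convex. The restricted pair is
admissible.
\end{proof}

\section{Closing the circle and gluing}\label{sec:gluing}

It remains to pass from an admissible pair to a closed manifold.

\begin{proposition}[Closing the circle]\label{prop:close}
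If a compact manifold \(W\) with nonempty boundary carries an
admissible pair \((g,r)\), then \(X_W\) admits a circle-invariant metric
of positive Ricci curvature.
\end{proposition}

We use Perelman's gluing theorem~\cite{Perelman}; detailed proofs are
given in~\cite{BWW,RW}.

\begin{lemma}[Gluing]\label{lem:gluing}
Suppose that two compact manifolds of positive Ricci curvature are
glued by an isometry of their boundaries, and that the sum of the
outward second fundamental forms is positive definite. Then the glued
manifold admits a smooth metric of positive Ricci curvature.
\end{lemma}

The metric is obtained by interpolating and mollifying in the signed
distance to the common boundary. These operations commute with
isometries. An isometric circle action on the two pieces which respects
the gluing therefore remains isometric.

\subsection{The cap}
Let \(h\) be the metric induced by \(g\) on \(\partial W\), and put
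\(j=\dim\partial W\). Identify \(D^2\) with the spherical cap
\[
 k=d\sigma^2+\sin^2\sigma\,d\theta^2,\qquad 0\le\sigma\le1 .
\]
Since \(\II_g>0\), we can fix \(\kappa>0\) such that
\begin{equation}\label{eq:kappa}
 \II_g>\kappa r^{-1}h .
\end{equation}
For \(\lambda>0\), define a metric on \(\partial W\times D^2\) by
\begin{equation}\label{eq:cap}
 G_{\rm cap}=e^{2a}h+e^{2b}k,\qquad
 a=\lambda\kappa(\cos\sigma-\cos1),\qquad b=\log(\lambda r).
\end{equation}
Here \(a\) is a smooth function on \(D^2\) and \(b\) is a smooth
function on \(\partial W\). The two diagonal blocks of the Ricci tensor
of this doubly warped product are
\begin{align*}
 &\Ric_h-2(\Hess_hb+db^2)-e^{2a-2b}\bigl(\Delta_ka+j|da|_k^2\bigr)h,\\
 &k-j(\Hess_ka+da^2)-e^{2b-2a}\bigl(\Delta_hb+2|db|_h^2\bigr)k.
\end{align*}
Its mixed entries are \(j\,db(Y)\,da(V)\), for \(Y\in T\partial W\) and
\(V\in TD^2\).

The derivatives of \(b\) do not depend on \(\lambda\), while
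\(a=O(\lambda)\) in \(C^2\) and
\(\Delta_ka=-2\lambda\kappa\cos\sigma\). In an orthonormal frame for
\(G_{\rm cap}\), the diagonal blocks are thus
\[
 \frac{2\kappa\cos\sigma}{\lambda r^2}\operatorname{Id}+O(1),\qquad
 \frac1{\lambda^2r^2}\operatorname{Id}+O(\lambda^{-1}),
\]
and the mixed block is \(O(1)\). Since \(\cos\sigma\ge\cos1>0\), the
cap has positive Ricci curvature for all small \(\lambda\).

\subsection{The second fundamental forms}

\begin{proof}[Proof of Proposition~\ref{prop:close}]
Give \(W\times S^1\) the metric
\[
 G_\lambda=g+(\lambda\sin1)^2r^2d\theta^2 .
\]
It has positive Ricci curvature for every \(\lambda>0\), and its
boundary metric agrees with that of \eqref{eq:cap} at \(\sigma=1\).
The outward normal of the cap is \((\lambda r)^{-1}\partial_\sigma\).
Both second fundamental forms are block diagonal. Their sum on
\(T\partial W\) and on a unit circle vector is, respectively,
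\[
 \II_g-\frac{\kappa\sin1}r\,h
 \qquad\text{and}\qquad
 \frac{\nu(r)}r+\frac{\cot1}{\lambda r}.
\]
The first is positive by \eqref{eq:kappa}, and the second is positive
for small \(\lambda\). Lemma~\ref{lem:gluing} now gives the required
invariant metric on \(X_W\).
\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem~\ref{thm:book}]
Realize \(D^n\) as a geodesic ball of radius \(\pi/4\) in the unit
sphere, and let \(r\) be the cosine of the distance to its center.
Then \(g+r^2d\theta^2\) has constant curvature one and
\(\partial D^n\) is strictly convex. This pair is admissible.

Write
\[
 W=W_0\subset W_1\subset\dots\subset W_l=D^n,
\]
where \(W_i\) is obtained from \(W_{i-1}\) by attaching a handle
\(D^p\times D^{n-p}\), with \(p\ge3\) depending on \(i\). Its cocore
\(\{0\}\times D^{n-p}\) is a neat submanifold of \(W_i\) of codimension
\(p\), with trivial normal bundle. The complement of an open tubular
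neighborhood of the cocore is diffeomorphic to \(W_{i-1}\). Applying
Theorem~\ref{thm:drill} for \(i=l,\dots,1\) gives an admissible pair on
\(W\), and Proposition~\ref{prop:close} gives the metric on \(X_W\).
The last assertion is Lemma~\ref{lem:handles}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
A closed tubular neighborhood of \(M\) in \(\Rr^{d+1}\) is
diffeomorphic to \(M\times[0,1]\). By Lemma~\ref{lem:handles},
\(D^{d+1}\) is obtained from it by attaching handles of index at least
three. Multiplication by \(D^{k-2}\) preserves the indices of the
handles. Hence Theorem~\ref{thm:book} applies to
\(W=M\times[0,1]\times D^{k-2}\), and
\[
 X_W\cong\partial(M\times D^{k+1})=M\times S^k. \qedhere
\]
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:spheres}]
We use the usual construction of an acyclic complex with fundamental
group \(\pi\); compare~\cite{Kervaire}. A finite presentation complex
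of \(\pi\) has free abelian second homology. Since \(H_2(\pi)=0\), a
basis is represented by maps of two-spheres. Attaching three-cells
along these maps gives an acyclic complex, which we replace by a
homotopy equivalent three-dimensional polyhedron \(K\).

Embed \(K\) in \(S^n\), let \(R\) be a smooth regular neighborhood, and
let \(W\) be the closure of \(S^n\setminus R\). The handles of \(R\)
have index at most three, so the dual handles have index at least
\(n-3\ge4\). It follows that \(\pi_1(\partial W)=\pi_1(R)=\pi\) and
that \(W\) is simply connected. Omitting one dual handle of index
\(n\) shows that \(W\) satisfies the hypothesis of
Theorem~\ref{thm:book}.

By Alexander duality, \(W\) is acyclic, and hence contractible. Thus
\(\partial W\) is a homology sphere. The manifold \(W\times D^2\) is
contractible and has simply connected boundary, so it is a disk by the
\(h\)-cobordism theorem. Therefore \(X_W\cong S^{n+1}\), and the fixed
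set of its circle action is \(\partial W\).
\end{proof}

\begin{remark}[Other starting manifolds]
In Theorem~\ref{thm:book}, the ball can be replaced by any manifold
with nonempty boundary which carries an admissible pair. One example
is a compact connected manifold of positive Ricci curvature with
nonempty strictly convex boundary. Solve \(\Delta f=-1\) with Dirichlet
boundary values, and take \(r=1+\eps f\) for small \(\eps>0\).
\end{remark}

\appendix
\section{Rounding a convex corner}

We include the standard argument used at the end of
Section~\ref{sec:drill}.

\begin{lemma}\label{lem:corner}
Let \(\Omega\) be a compact Riemannian manifold whose boundary consists
of two strictly convex faces meeting transversally, so that near the
corner \(\Omega\) is the intersection of the domains they bound. Then
the corner can be rounded inside \(\Omega\) so that the resulting
smooth boundary is strictly convex.
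\end{lemma}
\begin{proof}
Choose smooth functions \(f_1,f_2\le0\) on \(\Omega\), with \(f_i\)
vanishing exactly on the \(i\)-th face and \(df_i\ne0\) there. Strict
convexity says that \(\Hess f_i>0\) on \(\ker df_i\) along this face.
Replacing \(f_i\) by \(e^{Kf_i}-1\) for large \(K\), we may assume that
\(\Hess f_i>0\) in all directions near the face.

For \(\zeta>0\), choose a smooth convex function \(\vartheta\) with
\(\vartheta(y)=|y|\) for \(|y|\ge\zeta\), and put
\[
 f=\tfrac12\bigl(f_1+f_2+\vartheta(f_1-f_2)\bigr),\qquad
 \alpha=\tfrac12\bigl(1+\vartheta'(f_1-f_2)\bigr)\in[0,1].
\]
Then \(0\le f-\max\{f_1,f_2\}\le\zeta/2\), and
\[
 df=\alpha\,df_1+(1-\alpha)\,df_2,\qquad
 \Hess f\ge\alpha\Hess f_1+(1-\alpha)\Hess f_2 .
\]
The zero set of \(f\) differs from \(\partial\Omega\) only where
\(|f_1|,|f_2|\le2\zeta\). For small \(\zeta\), the differentials
\(df_1,df_2\) are independent there and both Hessians are positive.
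Hence \(\{f\le0\}\) has smooth strictly convex boundary. In coordinates
whose first two entries are \(f_1,f_2\), it is obtained by rounding the
vertex of a quadrant.
\end{proof}

\end{document}
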